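\documentclass[bibliography=totocnumbered]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\allowdisplaybreaks[1]

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corol}[prop]{Corollary}
\newtheorem{mythm}[prop]{Theorem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\tv}{\mathbf{t}}
\newcommand{\nv}{\mathbf{n}}
\newcommand*\diff{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{The Willmore flow of surfaces of revolution:\\ convergence and the speed of pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

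\begin{document}
\maketitle

\begin{abstract}
We study the Willmore flow of spheres and tori of revolution of arbitrary energy. The area stays comparable to its initial value, the flow continues uniquely through finitely many singular times, and it converges to a Willmore torus or to finitely many round spheres. The proof rests on a gradient inequality for long curves in the hyperbolic plane. For Blatt's singular spheres we also determine how fast the curvature grows: like $\exp(c/(T-t))$ for one open set of symmetric data, and doubly exponentially in infinite time for another.
\end{abstract}

\section{Introduction}

Let $f\colon\Sigma\to\R^3$ be a smooth immersion of a closed connected surface with unit normal $\nu$, second fundamental form $A$, mean curvature $H=\frac12(k_1+k_2)$, Gauss curvature $K=k_1k_2$ and area $\Ar(f)$. Its Willmore energy is
\[
 \W(f)=\int_\Sigma H^2\diff\mu .
\]
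The \emph{Willmore flow} is the $L^2$-gradient flow of $\W$, that is
\begin{equation}\label{eq:flow}
 \partial_tf=V\nu,\qquad V=-\Delta H-2H(H^2-K).
\end{equation}
Along a solution $\frac{\diff}{\diff t}\W=-\|V\|^2$, where $\|\cdot\|$ always denotes an $L^2$-norm.

Kuwert and Sch\"atzle \cite{KS01,KS02,KS04} proved that spheres with $\W\le8\pi$ converge to round spheres. For surfaces of revolution $\W$ is, up to constants, the elastic energy of the profile curve in the hyperbolic plane \cite{LS84a,BG86}. This was a motivation for the study of the hyperbolic elastic flow by Dall'Acqua and Spener \cite{DS17}, continued in \cite{MSp20}. That flow always exists globally, but, as pointed out in \cite{DS17}, it differs from \eqref{eq:flow}. For the Willmore flow itself, Dall'Acqua, M\"uller, Sch\"atzle and Spener \cite{DMSS} showed that tori of revolution with $\W\le8\pi$ converge to the Clifford torus.

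Above $8\pi$ there are spheres \cite{Bla09} and tori \cite{DMSS} of revolution whose flow does not converge smoothly; see also \cite{MBS25}. The obstruction is topological and says little about what the flow does instead. For instance, \cite[Theorem 1.4]{DMSS} leaves open whether the diameter can tend to infinity. This does happen for discs with clamped boundary \cite{BS26}, whereas near round spheres the area is controlled by \cite{KSch21}. Singularities of tori of revolution are analysed in \cite{DMRS}, where a flow that changes its topology is suggested and a solution starting from the inverted catenoid is constructed.

Here we describe the flow of closed surfaces of revolution with no restriction on the energy. By a \emph{weak sphere} we mean a $C^1$-immersed sphere of revolution which is smooth away from its two poles and has $\int|A|^2\diff\mu<\infty$. A \emph{chain} is a non-empty finite sequence of weak spheres in which the last pole of each is the first pole of the next. We say that $f(t)$ \emph{converges to the chain} if, on an open subset of $\Sigma$, it converges locally smoothly to these spheres without their poles, if the images converge in Hausdorff distance, and if the areas converge. No rescaling, translation or choice of a subsequence is involved.

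\begin{mythm}\label{thm:main}
Let $f_0$ be a smooth immersed sphere or torus of revolution with $\W(f_0)\le\Lambda$, and let $f$ be the solution of \eqref{eq:flow} with $f(0)=f_0$ on its maximal interval $[0,T)$.
\begin{enumerate}[(i)]
\item There is a constant $C$, depending only on $\Lambda$, such that
\[
 \frac1C\le\frac{\Ar(f(t))}{\Ar(f_0)}\le C\quad\text{for all }t<T,\qquad\int_0^T\|\partial_tf\|\diff t\le C\Ar(f_0).
\]
In particular the diameter stays comparable to its initial value.
\item As $t\to T$ one of the following occurs.
\begin{enumerate}[(a)]
\item $T=\infty$ and, up to reparametrisation, $f(t)$ converges smoothly to a round sphere or to a Willmore torus.
\item $T=\infty$ and $f(t)$ converges to a chain of round spheres. There are an integer $N\ge2$ and $c>0$ with $0\le\W(f(t))-4\pi N\le e^{-c\sqrt t}$ for large $t$.
\item $T<\infty$ and $f(t)$ converges to a chain.
\end{enumerate}
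\item In case (c) each sphere of the chain is the initial value of a unique Willmore flow, in the sense of Proposition \ref{prop:STE}. Repeating this gives a flow for all $t\ge0$ with non-increasing energy, at most $\Lambda/4\pi$ singular times and at most $\Lambda/4\pi$ components. As $t\to\infty$ it converges to a finite union of round spheres.
\end{enumerate}
\end{mythm}

Our second result concerns the basic singular example: two spheres which touch from the outside and are joined by a small self-intersecting catenoidal neck. Mayer and Simonett \cite{MS02} observed numerically that such a neck pinches, and Blatt \cite{Bla09} proved that a singularity forms in finite or infinite time. Let $\B$ be the class of spheres of revolution with $\W<10\pi$ which are symmetric under the reflection $x\mapsto-x$ of the axis, exchanging the poles, and whose profile curve turns by the total angle $3\pi$, oriented as in Section \ref{sec:rate}. We give $\B$ the $C^\infty$-topology.

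\begin{mythm}\label{thm:rate}
There is $\delta_1>0$ with the following properties.
\begin{enumerate}[(i)]
\item If $f_0\in\B$ satisfies $\Ar\|V\|\le\delta_1$ and $T<\infty$, then the limit
\[
 c_*=\lim_{t\to T}\,(T-t)\log\max|A(t)|
\]
exists in $(0,\infty]$.
\item For a non-empty open set of such data $T<\infty$ and $c_*<\infty$. For these,
\[
 \max|A(t)|=\exp\Big(\frac{c_*+o(1)}{T-t}\Big).
\]
\item For another non-empty open set of such data $T=\infty$, the flow converges to two round spheres touching from the outside, and
$\exp(e^{4t})\le\max|A(t)|\le\exp(e^{5t})$ for large $t$.
\end{enumerate}
\end{mythm}

Thus all three cases of Theorem \ref{thm:main}(ii) occur. The numbers $4$ and $5$ refer to spheres of radius close to one. The rate in (ii) is much faster than the power law with logarithmic correction known for the harmonic map heat flow \cite{RS13}. The reason is that a neck of radius $\lambda$ pulls the two sheets together with a force of size $1/\log(1/\lambda)$. This force behaves like a smooth function of time, and the neck closes when it reaches zero.

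Theorem \ref{thm:main} follows from a \L ojasiewicz inequality which holds uniformly on all surfaces of revolution of bounded energy (Theorem \ref{thm:LS}). Near a fixed smooth Willmore surface such an inequality is due to Chill, Fa\v sangov\'a and Sch\"atzle \cite{CFS}. The idea of proving one near bubble trees comes from the theory of harmonic maps, see \cite{Top04,MRS}. Our proof uses the conserved vector of elastic curves from \cite{LS84b,BG86} and the conformal Gauss map \cite{Bry84}.

The paper has the following structure. Section \ref{sec:prelim} contains the formulas for profile curves and the known results that we use. The gradient inequality is proved in Section \ref{sec:LS}, Theorem \ref{thm:main} in Section \ref{sec:LTB} and Theorem \ref{thm:rate} in Section \ref{sec:rate}. Three computations needed for the last of these are postponed to the appendix.

\section{Surfaces of revolution and the hyperbolic plane}\label{sec:prelim}

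We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. Unless stated otherwise, constants depend only on the energy bound $\Lambda$.

\subsection{The profile curve}

A surface of revolution is given by $(x,r\cos\phi,r\sin\phi)$, where $\gamma=(x,r)$ is a regular curve in $\Hyp^2=\{r>0\}$ with the metric $r^{-2}(\diff x^2+\diff r^2)$. This class is preserved by the flow \cite{Bla09,DMSS}. Let $s$ be hyperbolic arc length and $'=\partial_s$. For a torus $\gamma$ is closed, of length $\ell<\infty$. For a sphere $s\in\R$ and $\ell=\infty$. Define $\theta$ by $x'=r\cos\theta$, $r'=r\sin\theta$, and take $\nu=(-\sin\theta,\cos\theta)$. Then
\[
 k_1=\frac{\theta'}r,\quad k_2=-\frac{\cos\theta}r,\quad \diff\mu=2\pi r^2\diff s,\quad\Delta=r^{-2}\partial_s^2
\]
on functions of $s$, and the hyperbolic curvature of $\gamma$ is $\kappa=\theta'+\cos\theta=r(k_1-k_2)$. It follows that
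\begin{equation}\label{eq:theta}
 \theta'=\cos\theta+2rH,\qquad(r\cos\theta)'=-2Hrr',\qquad k_2'=\frac{\kappa\sin\theta}r .
\end{equation}
With $\E=\int\kappa^2\diff s$ we have
\begin{equation}\label{eq:energy}
 \W=\frac\pi2\E+2\pi\chi(\Sigma),\qquad\int|A|^2\diff\mu=2\pi\int(\theta'^2+\cos^2\theta)\diff s\le4\W .
\end{equation}
Comparing the first variations of $\E$ and $\W$ gives
\begin{equation}\label{eq:G}
 G:=2\kappa''+\kappa^3-2\kappa=-4r^3V,\qquad H''+\tfrac12\kappa^2H=-r^2V .
\end{equation}

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item The part of $\gamma$ in $\{r<\eta\}$ has Euclidean length at most $C\eta$.
\item If $\Ar\asymp1$, then $\ell\gtrsim1$, $\max r\asymp1$, and $|x|\lesssim1$ after a translation. Moreover
\begin{equation}\label{eq:Gsmall}
 \int\frac{|G|}r\diff s+\|G\|_{L^1(\diff s)}+\|G\|_{L^2(\diff s)}\lesssim\|V\| .
\end{equation}
\end{enumerate}
\end{lemma}

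\begin{proof}
The length in (i) is $\int_{r<\eta}r\diff s$. By \eqref{eq:energy} both $\int_{r<\eta}r\cos^2\theta\diff s$ and
\[
 \int_{r<\eta}r\sin^2\theta\diff s=\int\min(r,\eta)'\sin\theta\diff s=-\int\min(r,\eta)\,\theta'\cos\theta\diff s
\]
are at most $C\eta$. Hence $\Ar\lesssim(\max r)^2$. The upper bounds in (ii) follow from $\diam^2\asymp\Ar$, see \cite[Lemma 1.1]{Sim93}. For a torus $2\pi\le\int|\theta'|\diff s\lesssim\sqrt\ell$. Finally \eqref{eq:Gsmall} follows from \eqref{eq:G} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Two identities in Minkowski space}

We identify $\Hyp^2$ with the hyperboloid in $\R^{2,1}$, where $\langle a,b\rangle=-a_0b_0+a_1b_1+a_2b_2$, by
\[
 (x,r)\mapsto\frac1{2r}\big(x^2+r^2+1,\,2x,\,x^2+r^2-1\big).
\]
The Euclidean norm of a vector in $\R^{2,1}$ is written $|\cdot|$. The unit tangent $\tv$ and the unit normal $\nv$ of $\gamma$ satisfy $\gamma'=\tv$, $\tv'=\gamma+\kappa\nv$, $\nv'=-\kappa\tv$. In the situation of Lemma \ref{lem:basic}(ii),
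\begin{equation}\label{eq:frame}
 |\gamma|+|\tv|+|\nv|\lesssim1/r .
\end{equation}
Put
\[
 P=-2\kappa\gamma+2\kappa'\tv-\kappa^2\nv,\qquad Q=\langle P,P\rangle=4\kappa'^2-4\kappa^2+\kappa^4,\qquad y=\nv+\tfrac12\kappa\gamma .
\]
The vector $y$ is the part of the conformal Gauss map that is invariant under the rotations. Differentiating gives $y'=\frac12(\kappa'\gamma-\kappa\tv)$ and the two identities
\begin{equation}\label{eq:Py}
 P'=G\tv,\qquad y''+\tfrac12\kappa^2y=\tfrac14G\gamma .
\end{equation}
In particular $Q'=4G\kappa'$. The solutions of $G=Q=0$ are $\kappa=0$ and the translates of $\kappa=\pm2\sech s$. For $\kappa=\pm2\sech s$ the equation $\xi''+\frac12\kappa^2\xi=0$ has the solutions
\[
 \tanh s\qquad\text{and}\qquad Z(s):=s\tanh s-1 .
\]

\subsection{Known results on the flow}

There are universal constants $\varepsilon_*,c>0$ for which the following statements hold.
\begin{enumerate}[(F1)]
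\item If at time $t$ every ball of radius $R$ carries $\int|A|^2\diff\mu\le\varepsilon_*$, then $T\ge t+cR^4$ \cite[Theorem 1.2]{KS02}.
\item If a ball $B_R$ carries $\int|A|^2\diff\mu\le\varepsilon_*$ during $[t-cR^4,t]$, then $|\nabla^kA|\le C_kR^{-k-1}$ in $B_{R/2}$ at time $t$ \cite[Theorem 3.5]{KS01}.
\item If $T<\infty$, there are $t_j\to T$, $R_j\to0$ and $z_j\in\R^3$ such that $(f(t_j)-z_j)/R_j$ converges locally smoothly to a proper Willmore immersion which is not a union of planes \cite[Section 4]{KS01}.
\item The flow of a sphere with $\W\le8\pi$ is global and converges smoothly to a round sphere \cite[Theorem 5.2]{KS04}.
\item If the flow of a torus of revolution has $\liminf_{t\to T}\ell<\infty$, then it is global and converges smoothly, up to reparametrisation, to a Willmore torus \cite[Theorem 1.2]{DMSS}.
\item Every closed Willmore immersion $\bar f$ has a $W^{4,2}$-neighbourhood on which $|\W-\W(\bar f)|^{1-\alpha}\le C\|V\|$, for some $\alpha\in(0,\frac12]$ and $C$ depending on $\bar f$ \cite[Theorem 3.1]{CFS}.
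\end{enumerate}
We also use that the area inside a ball of radius $R$ is at most $CR^2$ \cite{Sim93}.

\section{The gradient inequality}\label{sec:LS}

\begin{mythm}\label{thm:LS}
For every $\Lambda$ there are a finite set $\mathcal C\subset\R$ and constants $\alpha\in(0,\frac12)$ and $C$ such that every sphere or torus of revolution with $\W\le\Lambda$ satisfies
\[
 \dist(\W,\mathcal C)^{1-\alpha}\le C\Ar\|V\| .
\]
\end{mythm}

Both sides are scale invariant. In this section we therefore assume that $\Ar\asymp1$ and $|x|\lesssim1$, and that $\delta:=\|V\|\le1$. The main case is that of long curves.

\begin{prop}\label{prop:long}
There are $\delta_0,\ell_0>0$ such that, if $\delta\le\delta_0$ and $\ell_0\le\ell\le\infty$, then
\[
 \sup|P|+\sup r|\kappa|\lesssim\delta,\qquad|\E-8n|\lesssim\delta^2\log(1/\delta),
\]
where $n$ is the number of components of $\{|\kappa|>1\}$.
\end{prop}

\subsection{Loops and gaps}

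We have $\|\kappa\|_\infty^2\le\E/\ell+2\sqrt\E\,\|\kappa'\|$ and $2\|\kappa'\|^2=\int(\kappa^4-2\kappa^2-G\kappa)\diff s$. Together with \eqref{eq:G} and \eqref{eq:Gsmall} this gives
\begin{equation}\label{eq:H2}
 \|\kappa\|_{W^{2,2}(\diff s)}\lesssim1 .
\end{equation}
Hence $\int|Q|\diff s\lesssim1$ and $\int|Q'|\diff s\lesssim\delta$, so that
\[
 Q_*:=\sup|Q|\lesssim\delta+1/\ell .
\]
Assume from now on that $\delta+1/\ell$ is small. We call the components of $\{|\kappa|>1\}$ \emph{loops} and those of $\{|\kappa|\le1\}$ \emph{gaps}.

Where $|\kappa|\ge1$, the point $(\kappa,\kappa')$ is $O(|Q|)$-close to one of the orbits $\pm2\sech$, and these cross $|\kappa|=1$ transversally. Let $\cosh s_*=2$. By Gronwall's inequality each loop $I=(s_-,s_+)$ has length $2s_*+O(\eta_I)$, where
\[
 \eta_I=|Q(s_-)|+\int_I|G|\diff s ,
\]
and on $I$ the function $\kappa$ is $O(\eta_I)$-close in $C^1$ to $\pm2\sech(s-s_--s_*)$. In particular $n\lesssim1$, and $|\kappa|<1$ in the interior of each gap.

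\begin{lemma}\label{lem:decay}
With $G$ extended periodically in the case of a torus,
\begin{equation}\label{eq:decay}
 |\kappa|+|\kappa'|\lesssim\sum_Ie^{-\dist(\cdot,I)/2}+e^{-|\cdot|/2}*|G| .
\end{equation}
Moreover $\int|Q|^{1/2}\diff s\lesssim Q_*^{1/2}\log(1/Q_*)+\delta$ and $\int|Q|\diff s\lesssim Q_*\log(1/Q_*)+\delta^2$.
\end{lemma}

\begin{proof}
On a gap $|\kappa|''\ge\frac14|\kappa|-\frac12|G|$ in the sense of distributions. The maximum principle gives \eqref{eq:decay} for $\kappa$, and equation \eqref{eq:G} on unit intervals gives it for $\kappa'$. Now integrate $|Q|^{1/2}\lesssim\min(Q_*^{1/2},|\kappa|+|\kappa'|)$ and its square, using \eqref{eq:Gsmall}.
\end{proof}

\subsection{Proofs of Proposition \ref{prop:long} and Theorem \ref{thm:LS}}

\begin{proof}[Proof of Proposition \ref{prop:long}]
On the gaps put
\[
 \psi=(1-\kappa^2/4)^{1/2},\qquad e=y/\psi,\qquad w=\psi y'-\psi'y=\psi^2e' .
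\]
Let $M=\sup|P|+\sup|w|$ and $\iota=Q_*^{1/2}+\int|Q|^{1/2}\diff s$. By Lemma \ref{lem:decay} the number $\iota$ is as small as we wish. At the poles of a sphere $\kappa$ and $\kappa'$ are $O(r^3)$, so $P$ and $w$ tend to zero there. In particular $M<\infty$.

\medskip
\textit{Step 1.} \underline{Up to sign, $w$ is almost constant.}
The vectors $e,w,P$ are mutually orthogonal, with $\langle e,e\rangle=1$ and $\langle w,w\rangle=-Q/16$. If $Q\ne0$, every $v\in\R^{2,1}$ therefore satisfies
$Q\langle v,e\rangle^2=Q\langle v,v\rangle+16\langle v,w\rangle^2-\langle v,P\rangle^2$.
Since $|Q|\le|P|^2$ we obtain
\begin{equation}\label{eq:Qe}
 |Q|^{1/2}|e|\lesssim M ,
\end{equation}
although $e$ itself need not be bounded. A computation gives $\psi''+\frac12\kappa^2\psi=-\frac Q{16\psi^3}-\frac{G\kappa}{8\psi}$. Hence, by \eqref{eq:Py}, \eqref{eq:frame} and \eqref{eq:Qe},
\[
 w'=\frac{\psi G}4\gamma+\Big(\frac Q{16\psi^2}+\frac{G\kappa}8\Big)e,\qquad\int_{\text{gaps}}|w'|\diff s\lesssim\delta+\iota M .
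\]

Next we cross a loop $I=(s_-,s_+)$. For $\kappa=\pm2\sech s$ and $G=0$ we have $y=a_1\tanh s+a_2Z$ with constant vectors $a_i$. Then $w=\pm a_2$ and $e=\pm(a_1+a_2(s-\coth s))$, with the sign of $s$. With $c_1=2(s_*-\coth s_*)$, continuous dependence in \eqref{eq:Py} thus gives in general
\begin{equation}\label{eq:cross}
 |w(s_+)+w(s_-)|+|e(s_+)+e(s_-)+c_1w(s_-)|\lesssim\eta_I(|e|+|w|)(s_-)+\int_I\frac{|G|}r\diff s\lesssim\delta+\iota M .
\end{equation}
In the last step we used \eqref{eq:Qe} for the term $|Q(s_-)|$ in $\eta_I$. For the other term we used $|e|+|w|\lesssim1/r$ and the fact that $\log r$ is $1$-Lipschitz.

Let $\sigma=\pm1$ be constant on gaps and change its sign at every loop. We have shown that the total variation of $\sigma w$, over $\R$ or over one period, is at most $C(\delta+\iota M)$. By \eqref{eq:Py} that of $P$ is at most $C\delta$.

\medskip
\textit{Step 2.} \underline{$M\lesssim\delta$.}
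For a sphere we start at a pole and find $M\lesssim\delta+\iota M$, as required.

For a torus choose $s_0$ in a gap with $r(s_0)\asymp1$. This is possible because loops have bounded length. From $\langle w,\tv\rangle=-\psi\kappa/2$ and $\langle w,\gamma\rangle=-\kappa'/(2\psi)$ we see that $|P(s_0)|\lesssim|w(s_0)|$. So Step 1 gives $M\lesssim|w(s_0)|+\delta$. Now we use that the curve closes. If $n$ is odd, $\sigma w$ changes its sign after one period, and hence $|w(s_0)|\lesssim\delta+\iota M$. If $n$ is even, $\sigma e$ is periodic. Its derivative on the gaps is $\sigma w/\psi^2$, and its jumps across the loops are $O(M+\delta)$ by \eqref{eq:cross}. Therefore
\[
 |w(s_0)|\int_{\text{gaps}}\psi^{-2}\diff s\lesssim(\delta+\iota M)\int_{\text{gaps}}\psi^{-2}\diff s+M+\delta .
\]
The integral is at least $\ell-C$. In both cases $M\lesssim\delta+(\iota+1/\ell)M$, and so $M\lesssim\delta$.

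It follows that $Q_*\lesssim\delta^2$ and $r|\kappa|=\frac r2|\langle P,\gamma\rangle|\lesssim\delta$. By \eqref{eq:Gsmall} we also get $\int|G\kappa|\diff s\lesssim\delta^2$, and thus $\eta_I\lesssim\delta^2$.

\medskip
\textit{Step 3.} \underline{The energy.}
Let $g(\kappa)=\kappa/(\psi(1+\psi))$. On the gaps
\[
 \big(\kappa'g(\kappa)\big)'=\kappa^2+\tfrac12Gg(\kappa)+\tfrac14Q\,\frac{\diff g}{\diff\kappa} ,
\]
and $\kappa'g(\kappa)=\mp(4-2\sqrt3)+O(Q_*)$ at the ends $s_\pm$ of a loop. By Lemma \ref{lem:decay} the gaps therefore contribute $n(8-4\sqrt3)+O(\delta^2\log(1/\delta))$ to $\E$. Each loop contributes $4\sqrt3+O(\delta^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LS}]
We may assume that $\Ar=1$ and that $\delta$ is small. If $\ell\ge\ell_0$, Proposition \ref{prop:long} and \eqref{eq:energy} give $\dist(\W,4\pi\N)\lesssim\delta^2\log(1/\delta)$.

Consider a sequence of tori with $\ell\le\ell_0$ and $\delta\to0$, parametrised with constant hyperbolic speed. On these $r\asymp1$. By \eqref{eq:H2} a subsequence of the curvatures converges in $C^1$, and then in $W^{2,2}$ by \eqref{eq:G}. So the immersions subconverge in $W^{4,2}$ to a smooth Willmore torus. The set of all such limits is compact. We cover it by finitely many neighbourhoods from (F6), and let $\mathcal C$ consist of their energies and of the multiples of $4\pi$ up to $\Lambda+4\pi$.
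\end{proof}

\section{Long time behaviour}\label{sec:LTB}

\subsection{Short time existence for weak spheres}

A radial function on a disc satisfies $|\partial_rh(r)|\lesssim\|\Delta h\|_{L^2(B_r)}$. Hence rotationally symmetric $W^{2,2}$-functions on a sphere of revolution embed into $C^1$.

Near its poles a weak sphere is a $W^{2,2}$-graph over a disc orthogonal to the axis. Smoothing it there, we can write it as $\bar f+h_0\bar\nu$. Here $\bar f$ is a smooth sphere of revolution, $\bar\nu$ is a smooth equivariant transversal field, parallel to the axis near the poles, and $h_0\in W^{2,2}$ is supported near the poles.

\begin{prop}\label{prop:STE}
For some $\tau>0$ there is a family $\bar f+h(t)\bar\nu$, $0<t\le\tau$, of smooth spheres of revolution with normal velocity $V$ such that $h(t)\to h_0$ in $W^{2,2}$ as $t\to0$. It is unique, and its energy tends to that of the weak sphere as $t\to0$.
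\end{prop}

\begin{proof}
The equation reads $\partial_th+a(h,\nabla h)\cdot\nabla^4h=R(h)$ and is parabolic. The remainder $R$ is a sum of terms $\nabla^2h*\nabla^3h$, $\nabla^3h$ and $(\nabla^2h)^j$, $j\le3$, with coefficients that are smooth in the point and in $(h,\nabla h)$. The operator frozen at $h_0$ has continuous coefficients, so it has maximal $L^2$-regularity \cite{DHP}. We work with the rotationally symmetric functions in
\[
 \mathbb E=W^{1,2}_tL^2\cap L^2_tW^{4,2}\cap C_tW^{2,2}\ \hookrightarrow\ C_tC^1\cap L^8_tW^{2,4}\cap L^{8/3}_tW^{3,4}\cap L^6_tW^{2,6} .
\]
The embeddings follow by interpolation, and their constants do not depend on $\tau\le1$. By H\"older's inequality the last three norms control $\nabla^2h*\nabla^3h$ and $(\nabla^2h)^3$ in $L^2_tL^2$. For the solution of the frozen homogeneous problem these norms, the $L^2_tW^{4,2}$-norm and the $C_tC^1$-distance from $h_0$ tend to zero with $\tau$. So on a small ball around it the map
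\[
 h\mapsto R(h)+\big(a(h_0,\nabla h_0)-a(h,\nabla h)\big)\cdot\nabla^4h\in L^2_tL^2
\]
has a small Lipschitz constant, and its value at the centre tends to zero with $\tau$. The contraction principle gives a solution, unique in $\mathbb E$. It does so with one $\tau$ for all symmetric data in a $W^{2,2}$-neighbourhood of $h_0$, and with Lipschitz dependence on the data.

Approximate $h_0$ by smooth symmetric data. The values of all the resulting solutions form a precompact subset of $W^{2,2}$, so curvature does not concentrate. By (F1) these solutions are smooth on $[0,\tau]$, and by (F2) their limit is smooth for $t>0$. Any other family as in the statement belongs to $\mathbb E$ on intervals starting at $t_1>0$. Letting $t_1\to0$ in the Lipschitz estimate proves uniqueness. Finally, $\W$ is continuous on $W^{2,2}\cap C^1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
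\textit{Step 1.} \underline{Area and length of the trajectory.}
By Theorem \ref{thm:LS},
\begin{equation}\label{eq:length}
 \int_0^t\frac{\|V\|}{\Ar}\diff t\lesssim\int_{\W(f(t))}^{\W(f_0)}\dist(E,\mathcal C)^{\alpha-1}\diff E\lesssim1 .
\end{equation}
Since $|\frac{\diff}{\diff t}\log\Ar|\le2\sqrt\Lambda\,\|V\|/\Ar$, part (i) follows. In the rest of the proof constants may depend on $f_0$.

\medskip
\textit{Step 2.} \underline{Decay of the energy.}
By (F5) we may assume that $\ell\to\infty$ in the case of a torus. Let $T=\infty$. Then $\|V\|\to0$ along a sequence of times, so $\W$ decreases to some $4\pi N$ by Proposition \ref{prop:long}. If $N=1$ the surface is a sphere, because tori of revolution have $\W\ge2\pi^2$ \cite{LS84a}, and (F4) gives (a). In any case, once $E=\W-4\pi N$ is small, Proposition \ref{prop:long} implies
\[
 -\frac{\diff E}{\diff t}=\|V\|^2\gtrsim\frac E{\log(1/E)} .
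\]
Hence $E\le e^{-c\sqrt t}$ for large $t$. Applying H\"older's inequality on unit intervals, we find both for finite and for infinite $T$ that
\begin{equation}\label{eq:half}
 \int_0^T\|V\|^{1/2}\diff t<\infty .
\end{equation}

\textit{Step 3.} \underline{Convergence away from the axis.}
A ball of radius $\eta r$ centred at distance $r$ from the axis has at least $c/\eta$ disjoint rotated copies. It therefore carries $\int|A|^2\diff\mu\lesssim\eta$. By (F2) we get $|\nabla^kA|\le C_kr^{-k-1}$ for $t$ away from $0$. Interpolation on intrinsic discs of radius $cr$ then gives
\[
 r^{k+3}|\nabla^kV|\le C_k\big(r^2\|V\|\big)^{1/2}.
\]
In particular $|\partial_t(r^3)|\lesssim\|V\|^{1/2}$. By \eqref{eq:half} the function $r$ converges uniformly on $\Sigma$. Let $U$ be the open set on which its limit is positive. On compact subsets of $U$ all derivatives of $V$ and of $\partial_tg=-2VA$ are integrable in time. So $f(t)$ converges locally smoothly on $U$ to an immersion.

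\medskip
\textit{Step 4.} \underline{The limit is a chain.}
We have $U\ne\emptyset$ because $\max r\asymp1$, and $U\ne\Sigma$ because $\ell\to\infty$. Thus every component of $U$ has as its limit profile an arc with $r\to0$ at both ends. On it $s\in\R$, the Euclidean length is finite, and $\int(\theta'^2+\cos^2\theta)\diff s<\infty$. It follows that $\cos\theta\to0$ and $\sin\theta\to\mp1$ as $s\to\pm\infty$. The arc therefore generates a weak sphere, of energy $4\pi+\frac\pi2\int\kappa^2\diff s$. By Fatou's lemma the sum of these energies is at most $\lim\W(f(t))$, so there are at most $\Lambda/4\pi$ of them.

Outside a large compact subset of $U$ we have $r<\eta$ for $t$ near $T$. By Lemma \ref{lem:basic}(i) this part of the profile has length $O(\eta)$. Hence consecutive spheres share a pole, and the images and the areas converge. If $T=\infty$, then $r|\kappa|\lesssim\|V\|\to0$ along a sequence of times, so the spheres are round. This proves (ii).

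\medskip
\textit{Step 5.} \underline{The number of singular times.}
Let $T<\infty$ and take a component of the blow-up (F3) which is not a plane. It is not compact, since $\Sigma$ is connected and the area is bounded below. Because $|A|\lesssim1/r$ we may take the $z_j$ on the axis, so it is a surface of revolution. Its profile has $G=0$ and $\kappa\in L^2(\R)$, and hence $Q=0$. As the component is neither a plane nor a round sphere, $\kappa$ is a translate of $\pm2\sech$, and $\int\kappa^2\diff s=8$. This amount is lost at the axis. So the sum of $\E$ over the chain is at most $\lim_{t\to T}\E-8$.

We restart each sphere by Proposition \ref{prop:STE}. The sum of $\E$ over all components never increases, is at most $2\Lambda/\pi$ initially, and drops by at least $8$ at each singular time. Hence there are at most $\Lambda/4\pi$ singular times. After the last one, (ii) applies to each component with $T=\infty$. This proves (iii).
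\end{proof}

\section{The speed of pinching}\label{sec:rate}

A surface $f\in\B$ has $x(-s)=-x(s)$, $r(-s)=r(s)$, $\theta(0)=0$ and $\theta(\infty)=3\pi/2$. The class $\B$ is preserved by the flow. Its members are not embedded, so they have $\W\ge8\pi$ \cite{LY82}. It suffices to consider the half $s\ge0$. In this section we assume
\begin{equation}\label{eq:small}
 \|V\|+|\Ar-8\pi|\le\delta
\end{equation}
with $\delta$ small. Constants are absolute, and $o(1)$ refers to $\delta\to0$. Put
\[
 \lambda=r(0),\qquad b=-H(0),\qquad\tilde b=b\,\big(\log(2/\lambda)-1\big).
\]

\subsection{The neck}

\begin{lemma}\label{lem:neck}
Let $f\in\B$ satisfy \eqref{eq:small}. Then $\lambda\lesssim\|V\|$, and there is $S=\log(1/\lambda)+O(1)$ such that $r\asymp e^{-|s-S|}$ for $s\ge0$ and the following hold.
\begin{enumerate}[(i)]
\item $H$ and $H'$ are bounded. On $[S,\infty)$ also $A$ and $\nabla H$ are bounded. On $[0,S]$,
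\[
 \cos\theta=\sech s+O(r),\quad r=\lambda\cosh s\,e^{O(r)},\quad r\cos\theta=\lambda+O(r^2),\quad k_1=\frac{\sech^2s}\lambda+O(1).
\]
In particular $\max|A|\asymp1/\lambda$.
\item Let $\xi''+U\xi=r^2g$ on $[0,S]$, where $U=\frac12\kappa^2$ or $U=r^2|A|^2$, and let $\xi(0)=-a$, $\xi'(0)=0$. Then
$|\xi-aZ|+|\xi'-aZ'|\lesssim r\big(\|g\|_{L^2(\diff\mu)}+|a|(1+s)\big)$.
\item For fixed small $r_0$, the part of the surface beyond the first point with $r=r_0$ is $o(1)$-close in $C^2$ to the unit sphere centred at $(-1,0,0)$.
\item $|H-bZ|+|H'-bZ'|\lesssim r$ on $[0,S]$. Moreover $0<b\lesssim\|V\|$ and $\tilde b=1+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:long} and $\W<10\pi$ there is at most one loop. At a zero of $\sin\theta$ in the interior of a gap we have $(\sin\theta)'=\kappa\cos\theta-1<0$, so each gap contains at most one such zero. Since $\theta$ takes the values $0$ and $\pm\pi$, there is exactly one loop. By symmetry it is centred at $0$, and $\lambda\lesssim\|V\|$. The vector $v=(-1,0,-1)$ satisfies $\langle\gamma,v\rangle=1/r$, and one finds
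\[
 \langle P(0),v\rangle=\kappa(0)(\kappa(0)-2)/\lambda=-2\kappa(0)b .
\]
Hence $|b|\lesssim\|V\|$, and $\kappa$ is close to $+2\sech s$ on the loop. So $\sin\theta$ has exactly one zero $S>0$, with $\theta\in(0,\pi)$ on $(0,S)$ and $\theta(S)=\pi$. From $|(\log r)'|\ge1-\cos^2\theta$ and \eqref{eq:energy} we get $r\asymp e^{-|s-S|}$.

Since $\log r$ is $1$-Lipschitz, \eqref{eq:decay} gives $|\kappa|\lesssim e^{-s/2}+\delta r^{1/2}$. Fix a large number $s_1$. By \eqref{eq:G} we have $|H|\le C(s_1)\delta$ on $[0,s_1]$, and clearly $|H(S)|\lesssim1$. The Green function of $\partial_s^2$ on $[s_1,S]$ gives
\[
 \sup_{[s_1,S]}|H|\lesssim1+\int_{s_1}^S\min(s-s_1,S-s)\big(\kappa^2|H|+r^2|V|\big)\diff s\lesssim1+(e^{-s_1}+\delta^2)\sup_{[s_1,S]}|H| .
\]
So $H$ is bounded on $[0,S]$. The function $\theta_0=\arcsin\tanh s$ solves $\theta_0'=\cos\theta_0$. As the cosine decreases on $[0,\pi]$, equation \eqref{eq:theta} gives $|\theta-\theta_0|\lesssim\int_0^sr\lesssim r$. The expansions in (i) follow from this and \eqref{eq:theta}.

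For $s\ge S$ we use $P(\infty)=0$ and $|\langle\tv(s'),\gamma(s)\rangle|\le e^{|s'-s|}$ to obtain
\[
 2|\kappa(s)|=|\langle P(s),\gamma(s)\rangle|\le\int_s^\infty|G(s')|e^{s'-s}\diff s'\lesssim\delta r(s)^2 .
\]
By \eqref{eq:theta}, both $k_1-k_2$ and the oscillation of $k_2$ are then $o(1)$ on the part considered in (iii). Integrating \eqref{eq:G} from $\infty$ gives $|H'|\lesssim r$ for $s\ge S$. This part is thus close to a round sphere. On $[0,S]$ we have $x=O(\lambda s+r^2)$, so in the limit $\delta\to0$ the sphere passes through the origin. Its area is $4\pi$, and $\theta(S)=\pi$ determines its side. This proves (iii).

In (ii) we have $U=2\sech^2s+O(r)$. The Volterra kernel of $\partial_s^2+2\sech^2s$ is $Z(s)\tanh s'-Z(s')\tanh s$. It and its $s$-derivative are $O(1+s-s')$. Since $r\asymp\lambda e^s$, the function $m=(|\xi-aZ|+|\xi'-aZ'|)/r$ satisfies $m\lesssim\|g\|+|a|(1+s)+\int_0^srm$. Gronwall's inequality gives (ii).

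Apply (ii) to $\xi=H$. At the point where $r=r_0$, with $r_0$ small, it shows that $|b|S\lesssim1$. This gives the first claim of (iv) and the bound for $H'$. At the same point (iii) yields $1+o(1)=\tilde b+O(r_0)$. As $r_0$ is arbitrary, $\tilde b=1+o(1)$.
\end{proof}

The next estimate is uniform in $\lambda$. It depends on the sign of $b$, which makes the energy convex in the direction that shrinks the neck. The proof is given in Appendix \ref{app:convex}.

\begin{prop}\label{prop:convex}
A flow in $\B$ satisfies $\frac{\diff}{\diff t}\|V\|^2\le C\|V\|^2$ whenever \eqref{eq:small} holds.
\end{prop}

\begin{corol}\label{cor:trap}
Given $\delta$, let $f_0\in\B$ satisfy $\|V\|+|\Ar-8\pi|\le\varepsilon$ with $\varepsilon$ small enough. Then \eqref{eq:small} holds on $[0,T)$, and $b\lesssim\|V\|\lesssim\sqrt\varepsilon$. If $T<\infty$, then $b\to0$ as $t\to T$.
\end{corol}

\begin{proof}
By Proposition \ref{prop:long}, $\int_0^T\|V\|^2\diff t\le\W(f_0)-8\pi\lesssim\varepsilon$. By \eqref{eq:length} the change of the area tends to zero with $\varepsilon$. As long as \eqref{eq:small} holds, Proposition \ref{prop:convex} gives $\|V\|^2\lesssim\varepsilon$, so \eqref{eq:small} never fails. Finally (F1) and $|A|\lesssim1/\lambda$ imply $\lambda^4\lesssim T-t$.
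\end{proof}

\subsection{The contact problem}

We write surfaces near the sphere of Lemma \ref{lem:neck}(iii) as radial graphs $(-1,0,0)+(1+h(q))q$, $q\in\Sph^2$. All functions on $\Sph^2$ are rotationally symmetric. Let $p=(1,0,0)$ and let $d$ be the distance from $p$. Put
\[
 X=\{h\in W^{2,2}(\Sph^2):h(p)=0\}\subset C^1 .
\]
The condition $h(p)=0$ says that the graph touches its mirror image at the origin. Let $\chi_\rho$ be a standard cut-off function, equal to $0$ for $d\le\rho$ and to $1$ for $d\ge2\rho$. By symmetry and Hardy's inequality, $\|h/d^2\|+\|\nabla h/d\|\lesssim\|h\|_X$. Hence multiplication by $\chi_\rho$ is uniformly bounded on $X$ and converges strongly to the identity.

The integrand of $\W$ is a quadratic polynomial in $\nabla^2h$, with coefficients smooth in $(h,\nabla h)$. So $\W$ is smooth near $0\in X$, with $\W'(0)=0$ and $\W''(0)(h,h)=\frac12\int\Delta h(\Delta h+2h)\ge0$. Let $L$ be the self-adjoint operator in $L^2$ given by this form on $X$, and let $D$ be its domain, with norm $\|(L+1)h\|$. For graphs the flow \eqref{eq:flow} reads $\partial_th=F(h)$, where
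\begin{equation}\label{eq:weak}
 \int m(h)F(h)\varphi=-\W'(h)\varphi
\end{equation}
for $\varphi$ vanishing near $p$. Here $m(h)$ is a smooth function of $(h,\nabla h)$ with $m(0)=1$. We regard $F(h)$ as a function on $\Sph^2\setminus\{p\}$. The following lemma is proved in Appendix \ref{app:contact}.

\begin{lemma}\label{lem:contact}
\begin{enumerate}[(i)]
\item $F$ is smooth from a neighbourhood of $0\in D$ to $L^2$, with $F'(0)=-L$. On this neighbourhood \eqref{eq:weak} holds for all $\varphi\in X$, and
\[
 H(h)=\beta(h)\log d+\tilde\beta(h)+O(d^{1/2}),
\]
where $\beta$ is a bounded linear functional on $D$ which vanishes on smooth functions, and $\tilde\beta$ is bounded.
\item For small $u_0\in D$ the equation $\partial_tu=F(u)$ has a solution $u(t)=\Psi_t(u_0)$ in $C([0,3];D)$. For $j\le3$ the map $u_0\mapsto t^j\partial_t^j\Psi_t(u_0)\in L^\infty((0,3);D)$ is smooth.
\item $L$ has a one-dimensional kernel and simple positive eigenvalues $\omega_1<\omega_2<\dots$, with $4<\omega_1<5$. Their eigenfunctions $\varphi_j$ can be normalised by $\beta(\varphi_j)=1$.
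\end{enumerate}
\end{lemma}

The flow follows solutions of this problem up to errors that are exponentially small in $1/b$.

\begin{prop}\label{prop:shadow}
Consider a flow as in Corollary \ref{cor:trap} and an interval $I=[t_0,t_1)\subset[0,T)$ of length at most $3$. Put $B=\sup_Ib$ and $\rho=e^{-1/(4B)}$. Over $\{d\ge\rho\}$ the half $s\ge0$ of the surface is the radial graph of a function $h(t)$. Let $u_0\in D$ be the small solution of
\begin{equation}\label{eq:project}
 F(u_0)-u_0=\chi_\rho\big(F(h(t_0))-h(t_0)\big),
\end{equation}
and let $u(t)=\Psi_{t-t_0}(u_0)$. Then $\|u_0\|_D=o(1)$, and for $t,t'\in I$
\begin{gather}
 \|\chi_\rho h(t)-u(t)\|\lesssim\rho,\qquad|b(t)-\beta(u(t))|\lesssim\rho^{1/7},\label{eq:shadow}\\
 |b(t)-b(t')|+|\tilde b(t)-\tilde b(t')|\lesssim(\rho+|t-t'|)^{1/7}.\label{eq:holder}
\end{gather}
\end{prop}

\begin{proof}
\textit{Step 1.} \underline{An approximate solution.}
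By Lemma \ref{lem:neck}(iv) we have $\lambda\le\rho^3$ on $I$. On the part of $[0,S]$ where $r\ge\rho/2$, Lemma \ref{lem:neck}(i) gives $x=O(r^2)$, $\cos\theta=O(r)$ and $|A|\lesssim1$. With Lemma \ref{lem:neck}(iii) we see that $h$ exists, that $|\nabla^jh|\lesssim d^{2-j}$ for $j\le2$, and that $\hat h=\chi_\rho h$ satisfies $\|\hat h\|_X=o(1)$. Also $\|\partial_t\hat h\|\lesssim\|V\|$. Since $F-\mathrm{id}$ is a local diffeomorphism from $D$ to $L^2$, the function $u_0$ exists and is $o(1)$. By Lemma \ref{lem:neck}(i) and (iv),
\begin{equation}\label{eq:Hlog}
 H(\hat h)=b\log d+\tilde b+O(d)\qquad\text{for }2\rho\le d\le1 .
\end{equation}
We claim that the pair $(h_1,g_1)=(\hat h,\partial_t\hat h)$ satisfies
\begin{equation}\label{eq:approx}
 \Big|\int m(h_1)g_1\varphi+\W'(h_1)\varphi\Big|\lesssim\rho\|\varphi\|_X\qquad\text{for all }\varphi\in X .
\end{equation}
Indeed the left-hand side vanishes for $\chi_{2\rho}\varphi$. The remainder $(1-\chi_{2\rho})\varphi$ is supported in a set of area $O(\rho^2)$, on which $\hat h$ is bounded in $C^2$.

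\medskip
\textit{Step 2.} \underline{Comparison of two approximate solutions.}
On a small ball in $X$ we have $\frac12\le m\le2$ and $\W''(v,v)\ge2c\|v\|_X^2-\frac14\|v\|^2$ for some $c>0$. Let $(h_1,g_1)$ and $(h_2,g_2)$ be small in $X\times L^2$ and satisfy \eqref{eq:approx}. We test with $v=h_1-h_2$ and use $\|m(h_1)-m(h_2)\|_\infty\lesssim\|v\|_X$. This gives
\begin{equation}\label{eq:mono}
 \int m(h_2)(g_1-g_2)v+c\|v\|_X^2\le\tfrac14\|v\|^2+C\rho^2 .
\end{equation}
In particular $\|v\|_X\lesssim\eta^{1/2}$, where $\eta=\rho+\|v\|$.

Suppose also that $H(h_i)=b_i\log d+\tilde b_i+O(d^{1/2})$ for $2\rho\le d\le1$. Since $\|H(h_1)-H(h_2)\|\lesssim\eta^{1/2}$, averaging over the annuli $\eta^{1/3}<d<2\eta^{1/3}$ and $2\eta^{1/3}<d<4\eta^{1/3}$ gives
\begin{equation}\label{eq:forces}
 |b_1-b_2|+|\tilde b_1-\tilde b_2|\lesssim\eta^{1/6}\log(1/\eta)\lesssim\eta^{1/7}.
\end{equation}

\textit{Step 3.} \underline{Conclusion.}
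Taking $h_1=\hat h(t)$ and $h_2=\hat h(t')$ in \eqref{eq:forces} proves \eqref{eq:holder}. Now take $h_1=\hat h$, $h_2=u$ and $g_i=\partial_th_i$. At $t_0$ we have $g_1-g_2=v$ by \eqref{eq:project}, so \eqref{eq:mono} gives $\|v(t_0)\|\lesssim\rho$. Moreover
\[
 \|\partial_tm(u)\|_\infty\lesssim\|\partial_tu\|_X\lesssim\|\partial_tu\|^{1/2}\|\partial_tu\|_D^{1/2}\lesssim(t-t_0)^{-1/2}.
\]
So \eqref{eq:mono} implies $\frac{\diff}{\diff t}\int m(u)v^2\lesssim(t-t_0)^{-1/2}\|v\|^2+\rho^2$. Gronwall's inequality gives $\|v\|\lesssim\rho$ on $I$, and \eqref{eq:forces} completes the proof of \eqref{eq:shadow}.
\end{proof}

Suitable initial surfaces are constructed in Appendix \ref{app:data}.

\begin{lemma}\label{lem:data}
Let $\varphi\in D$ with $\beta(\varphi)>0$ and let $\eta>0$. For every small $\varepsilon>0$ there is a non-empty open set of $f_0\in\B$ with $\|V\|+|\Ar-8\pi|\le C(\varphi)\varepsilon$ for which the solution of \eqref{eq:project} at $t_0=0$ satisfies $\|u_0-\varepsilon\varphi\|_D\le\eta\varepsilon$ whenever $\lambda^{1/3}\le\rho\le\varepsilon^2$.
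\end{lemma}

By Corollary \ref{cor:trap} the number $\rho$ in Proposition \ref{prop:shadow} is then at most $e^{-c/\sqrt\varepsilon}$, so the lemma applies to it.

\subsection{Proof of Theorem \ref{thm:rate}}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
After scaling we are in the situation of Corollary \ref{cor:trap}. By Lemma \ref{lem:neck},
\begin{equation}\label{eq:logA}
 \log\max|A|=\tilde b/b+O(1),\qquad\tilde b=1+o(1).
\end{equation}

\textbf{Part (i).} Let $B(\tau)=\sup_{[T-\tau,T)}b$. Since $b\to0$ as $t\to T$, estimate \eqref{eq:holder} gives $B(\tau)\lesssim\tau^{1/7}+e^{-1/(28B(\tau))}$. As $B$ is small, the last term can be absorbed, and $B(\tau)\lesssim\tau^{1/7}$. By \eqref{eq:holder} again, $\tilde b$ has a limit $\tilde b(T)>0$.

Put $\tau_n=2^{-n}\min(T,1)$ and $\eta_n=e^{-1/(28B(\tau_n))}$. Then $\eta_n\le\eta_0$, and $\eta_n$ decays faster than every power of $\tau_n$. So $\eta_n\lesssim\eta_0^{1/2}\tau_n^9$. Proposition \ref{prop:shadow} on $[T-\tau_n,T)$ gives a function $b_n=\beta(u)$ with
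\[
 |b-b_n|\lesssim\eta_n,\qquad|\partial_t^jb_n(t)|\lesssim(t-T+\tau_n)^{-j}\quad\text{for }j\le3 .
\]
On $[T-\tau_{n+2},T]$ the difference $b_n-b_{n+1}$ is $O(\eta_n)$ and its third derivative is $O(\tau_n^{-3})$. By interpolation its $C^2$-norm there is at most $C\eta_n^{1/3}\tau_n^{-2}\lesssim\eta_0^{1/6}\tau_n$. These bounds are summable. Hence $\partial_t^2b_n$ is bounded on $[T-\tau_{n+1},T]$ uniformly in $n$, and there is a number $c_0$ with
\begin{equation}\label{eq:c0}
 |\partial_tb_n(T)+c_0|\lesssim\eta_0^{1/6}\tau_n\qquad\text{for all }n\ge0 .
\end{equation}
Also $b_n(T)=O(\eta_n)$. Taylor's formula for $b_n$, evaluated on $[T-\tau_{n+1},T-\tau_{n+2}]$, now shows that
\[
 b(t)=c_0(T-t)+O\big((T-t)^2\big)\qquad\text{as }t\to T .
\]
Since $b>0$ we have $c_0\ge0$, and \eqref{eq:logA} gives (i) with $c_*=\tilde b(T)/c_0$.

\medskip
\textbf{Part (ii).} Take the data of Lemma \ref{lem:data} for $\varphi=e^{(\omega_2-\omega_1)/2}\varphi_2-\varphi_1$, with $\eta$ small and then $\varepsilon$ small. The function
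\[
 \bar b(t)=\beta(e^{-tL}\varphi)=e^{-\omega_1t}\big(e^{(\omega_2-\omega_1)(1/2-t)}-1\big)
\]
is positive for $t<\frac12$, negative for $t>\frac12$, and has a simple zero at $\frac12$. By Lemma \ref{lem:contact}(ii) we have $\beta(\Psi_t(u_0))=\varepsilon(\bar b(t)+O(\eta))$, uniformly on $[0,1]$ and in $C^1([\frac14,1])$. The error in \eqref{eq:shadow} is $o(\varepsilon)$. Since $b>0$, it follows that $T<1$. Since $b\to0$ at $T$, it follows that $T=\frac12+O(\eta)$. Finally \eqref{eq:c0} with $n=0$ gives $c_0=\varepsilon(-\partial_t\bar b(\frac12)+O(\eta))>0$.

\medskip
\textbf{Part (iii).} The round spheres through the origin form a smooth curve of equilibria in $D$, tangent to $\ker L$. Every small $u\in D$ is uniquely the sum of such a sphere and a function $z(u)\perp\ker L$, and $\beta(u)=\beta(z(u))$. The smooth map $z\circ\Psi_t$ vanishes where $z$ does. Hence, for $\|u\|_D=o(1)$,
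\begin{equation}\label{eq:z}
 \|z(\Psi_t(u))-e^{-tL}z(u)\|_D=o(1)\,\|z(u)\|_D\qquad\text{for }t\in[0,3].
\end{equation}
Let $\mathcal K_\eta$ be the cone of all $z=a\varphi_1+z^\perp$ with $a>0$, $z^\perp\perp\ker L\oplus\R\varphi_1$ and $\|z^\perp\|_D\le\eta a$. Fix $\eta$ so small that $a/2\le\beta(z)\le2a$ on $\mathcal K_{2\eta}$, and fix $\vartheta\in(e^{\omega_1-\omega_2},1)$. Suppose that $z(u)\in\mathcal K_\eta$. By \eqref{eq:z}, $z(\Psi_t(u))$ then lies in $\mathcal K_{2\eta}$ and has coefficient $(e^{-\omega_1t}+o(1))a$. For $t=1$ it lies in $\mathcal K_{\vartheta\eta}$.

Take the data of Lemma \ref{lem:data} for $\varphi=\varphi_1$, with an accuracy much smaller than $\eta$. For $n<T$ let $u^n$ be the solution given by Proposition \ref{prop:shadow} on $I_n=[n,n+3)\cap[0,T)$, and let $B_n=\sup_{I_n}b$. We prove by induction that
\begin{equation}\label{eq:induct}
 T>n+3,\qquad z(u^n(n+1))\in\mathcal K_\eta\text{ with coefficient }a_n,\qquad b\asymp a_n\text{ on }I_n .
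\end{equation}
For $n=0$ we have $z(u^0(0))\in\mathcal K_\eta$, and \eqref{eq:shadow} gives $b\asymp\varepsilon$ on $I_0$. Then $T>3$ by Corollary \ref{cor:trap}.

Assume \eqref{eq:induct} for $n$ and put $\rho=e^{-1/(4\max(B_n,B_{n+1}))}$. By \eqref{eq:shadow}, $\|u^{n+1}-u^n\|\lesssim\rho$ on $[n+1,n+3)$. Near $t=n+2$ the second time derivatives are bounded, so at that time $\|F(u^{n+1})-F(u^n)\|\lesssim\rho^{1/2}$. As $F-\mathrm{id}$ is a local diffeomorphism,
\begin{equation}\label{eq:jump}
 \|u^{n+1}(n+2)-u^n(n+2)\|_D\lesssim\rho^{1/2}.
\end{equation}
We use \eqref{eq:shadow} and \eqref{eq:z} for $u^n$ on $[n+1,n+2]$, and for $u^{n+1}$ on the rest of $I_{n+1}$. This gives $B_{n+1}\lesssim a_n+\rho^{1/7}$. As also $B_n\lesssim a_n$, we conclude that $\rho^{1/7}=o(1)a_n$. By \eqref{eq:jump}, $z(u^{n+1}(n+2))$ therefore lies in $\mathcal K_\eta$, with
\[
 a_{n+1}=(e^{-\omega_1}+o(1))\,a_n .
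\]
The same use of \eqref{eq:shadow} now gives $b\asymp a_{n+1}$ on $I_{n+1}$, with constants independent of $n$. So $T>n+4$ by Corollary \ref{cor:trap}, and the induction is complete.

Thus $T=\infty$. Since $4<\omega_1<5$, the bounds for $\max|A|$ follow from \eqref{eq:logA}. The limit is identified by Theorem \ref{thm:main} and Lemma \ref{lem:neck}.
\end{proof}

\appendix
\section{Technical proofs}

\subsection{Proof of Proposition \ref{prop:convex}}\label{app:convex}

Let $J=\Delta+|A|^2$. For the variation $f+\tau\xi\nu$ we have at $\tau=0$
\begin{align*}
 \partial_\tau\diff\mu&=-2H\xi\diff\mu,\qquad\partial_\tau^2\diff\mu=(|\nabla\xi|^2+2K\xi^2)\diff\mu,\qquad\partial_\tau H=\tfrac12J\xi,\\
 \partial_\tau^2H&=2\xi\langle A,\nabla^2\xi\rangle+A(\nabla\xi,\nabla\xi)-H|\nabla\xi|^2+2\xi\langle\nabla H,\nabla\xi\rangle+2H(|A|^2-K)\xi^2 .
\end{align*}
Integrating by parts, with $\operatorname{div}A=2\nabla H$, we find that the second derivative of $\W$ is
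\[
 \mathcal Q(\xi)=\int\Big(\tfrac12(J\xi)^2-2HA(\nabla\xi,\nabla\xi)-4\xi A(\nabla H,\nabla\xi)+R\Big)\diff\mu,
\]
where $|R|\lesssim H^2|\nabla\xi|^2+|H||\nabla H||\xi||\nabla\xi|+H^2|A|^2\xi^2$. Along the flow the normal part of $\partial_t^2f$ is $(\partial_tV)\nu$. So $\frac{\diff^2}{\diff t^2}\W=\mathcal Q(V)-\int V\partial_tV\diff\mu$, which gives
\begin{equation}\label{eq:dV}
 \frac12\frac{\diff}{\diff t}\|V\|^2=-\mathcal Q(V)+\int HV^3\diff\mu .
\end{equation}

Let $\xi=V$, which is even in $s$, and put $a=-\xi(0)$, $Y=\|J\xi\|$ and $\tilde Y=Y+|a|S$. By Lemma \ref{lem:neck}(ii), $|\xi-aZ|+|\xi'-aZ'|\lesssim r\tilde Y$ on $[0,S]$. Let $r(s_0)=r_0$, where $s_0<S$ and $r_0$ is small. On $[0,s_0]$ the two terms of $\mathcal Q$ that contain $A$ explicitly contribute
\[
 -4\pi\int_0^{s_0}k_1\big(H\xi'^2+2\xi H'\xi'\big)\diff s .
\]
We replace $k_1,H,\xi$ by $\lambda^{-1}\sech^2s,\,bZ,\,aZ$. Since $2Z\sech^2s=-Z''$, the result is
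\[
 \frac{6\pi ba^2}\lambda\int_0^{s_0}Z''Z'^2\diff s=(2\pi+o(1))\frac{ba^2}\lambda .
\]
By Lemma \ref{lem:neck} and $\lambda^{-1}\sech^2s\asymp\lambda/r^2\asymp e^{-s}/r$, the error of this replacement and the contribution of $R$ on $[0,s_0]$ are together bounded by a multiple of
\begin{align*}
 &\int_0^{s_0}\frac\lambda{r^2}\Big(r(1+s)\big(a^2+|a|\tilde Y\big)+r^2\tilde Y^2\Big)\diff s+\int_0^{s_0}(\xi^2+\xi'^2)\diff s\\
 &\qquad\lesssim a^2S^3+|a|Y+(\lambda S+r_0^2)Y^2 .
\end{align*}
We fix $r_0$ so small that this error is at most $\frac1{50}Y^2+Ca^2S^3$.

On $s\ge s_0-1$ both $A$ and $\nabla H$ are bounded. Integrating by parts with a cut-off function gives $\int_{s\ge s_0}|\nabla\xi|^2\diff\mu\lesssim Y\|\xi\|+\|\xi\|^2$. So the terms of $\mathcal Q$ other than $\frac12(J\xi)^2$ contribute at most $\frac1{50}Y^2+C\|\xi\|^2$ in absolute value on $s\ge s_0$. Adding the two halves, we obtain
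\[
 \mathcal Q(\xi)\ge\tfrac14Y^2+\Big(\frac b\lambda-CS^3\Big)a^2-C\|\xi\|^2\ge\tfrac14Y^2+S^2a^2-C\|\xi\|^2 ,
\]
because $b/\lambda\asymp e^S/S$. For $s\ge S$ we have $|\xi'|=|\int_s^\infty r^2\Delta\xi|\lesssim r(Y+\|\xi\|)$. Hence $\sup|\xi|\lesssim\tilde Y+\|\xi\|$. The cubic term in \eqref{eq:dV} is thus at most $C(\tilde Y+\|V\|)\|V\|^2$, and Young's inequality finishes the proof.\qed

\subsection{Proof of Lemma \ref{lem:contact}}\label{app:contact}

(i) A function $h\in X$ lies in $D$ exactly if $\Delta(\Delta+2)h$ is the sum of an $L^2$-function and a multiple of the Dirac mass at $p$. Let $\Gamma$ be smooth away from $p$ and equal to $-\frac12d^2\log d$ near $p$. By elliptic regularity $D$ consists of the functions
\[
 h=h_1+\beta\Gamma,\qquad h_1\in W^{4,2},\quad h_1(p)=0,\quad\beta\in\R .
\]
This defines $\beta(h)$. Near $p$ we have $|\nabla^jh|\lesssim d^{2-j}|\log d|\,\|h\|_D$ for $j\le2$, and $|\nabla^j\Gamma|\lesssim d^{2-j}$ for $j=3,4$.

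By rotational invariance, $F(h)+\frac12\Delta(\Delta+2)h$ is a finite sum of complete contractions of at least two factors $\nabla^jh$, $0\le j\le4$, multiplied by smooth functions of $(h,|\nabla h|^2)$. Apart from factors $h$ and $\nabla h$, each term is of the form $\nabla^4h$, $\nabla^2h*\nabla^3h$, $\nabla^3h$ or $(\nabla^2h)^j$ with $j\le3$. A complete contraction has an even number of indices. So $\nabla^4h$ is accompanied by $h$ or by two factors $\nabla h$, and $\nabla^3h$ is accompanied by $\nabla h$. Each contraction is therefore a bounded multilinear map from $D$ to $L^2$. Hence $F$ is smooth, with $F'(0)=-L$. Identity \eqref{eq:weak} extends to $X$ because $\chi_\rho\varphi\to\varphi$. Finally
\[
 H(h)=1-\tfrac12\Delta h+O\big((|h|+|\nabla h|^2)(1+|\nabla^2h|)\big),
\]
and $W^{4,2}\subset C^{2,1/2}$. This gives the expansion of $H$.

(ii) The operator $-L$ generates an analytic semigroup and has dense domain. So $u\mapsto(\partial_tu+Lu,u(0))$ is an isomorphism between the spaces of continuous functions with weighted H\"older seminorms of \cite[Sections 4.3 and 8.1]{Lun95}, on the interval $[0,4]$. By the implicit function theorem, $\partial_tu=\vartheta F(u)$, $u(0)=u_0$, has a unique small solution, which depends smoothly on $(u_0,\vartheta)$ near $(0,1)$. This solution is $\Psi_{\vartheta t}(u_0)$. Differentiating with respect to $\vartheta$, as in \cite{Ang90}, gives the claim.

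(iii) On spherical harmonics of degree $l$ the operator $\frac12\Delta(\Delta+2)$ acts by $\mu_l=\frac12(l-1)l(l+1)(l+2)$. The kernel of $L$ is spanned by $1-\cos d$. Zonal harmonics do not vanish at $p$, so an eigenfunction of $L$ with eigenvalue $\omega>0$ has $\beta\ne0$. Expanding the Dirac mass in Legendre polynomials $P_l$, we see that $\omega\ne\mu_l$ for all $l$, and that the eigenfunction is a multiple of $\sum_l\frac{2l+1}{\mu_l-\omega}P_l(\cos d)$. It vanishes at $p$ exactly if
\[
 -\frac4\omega+\frac5{12-\omega}+\sum_{l\ge3}\frac{2l+1}{\mu_l-\omega}=0 .
\]
The left-hand side increases from $-\infty$ to $\infty$ between consecutive poles. Since $\sum_{l\ge3}(2l+1)/\mu_l=\frac14$ and $\mu_3=60$, it is negative at $\omega=4$ and positive at $\omega=5$.\qed

\subsection{Proof of Lemma \ref{lem:data}}\label{app:data}

By density we may assume that $\varphi-\beta(\varphi)\Gamma$ is smooth. In this proof constants depend on $\varphi$, the letter $k$ denotes some fixed power, and expansions may be differentiated with $r\partial_r$. Near the origin the graph of $\varepsilon\varphi$ has
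\[
 H=b\log r+\tilde b+O(r^2|\log r|^k),\qquad V=O(|\log r|^k),
\]
where $b=\varepsilon\beta(\varphi)$ and $\tilde b=1+O(\varepsilon)$. Define $\lambda$ by $\tilde b=b(\log(2/\lambda)-1)$, so that $\lambda\le e^{-c/\varepsilon}$. Put $\sigma=\varepsilon^2$.

Since $Z$ is even, $Z(s)=\zeta(\cosh s)$ for a smooth function $\zeta$. Let the neck be the symmetric curve which starts with $x=0$, $r=\lambda$, $\theta=0$ and solves \eqref{eq:theta} with the prescribed mean curvature $H=b\zeta(r/\lambda)$. We follow it up to $r=2\sigma$. Write $j=1+\log(r/\lambda)$. Then $|H|\lesssim bj\lesssim1$. By \eqref{eq:theta} we have $r\asymp\lambda e^s$, and both $\cos\theta$ and $\theta'$ equal $\lambda/r+O(rbj)$. By \eqref{eq:G},
\[
 -r^2V=(1-\cos^2\theta)(r\partial_r)^2H+\theta'\cos\theta\;r\partial_rH+\tfrac12(\theta'+\cos\theta)^2H .
\]
The right-hand side vanishes if $\cos\theta$ and $\theta'$ are replaced by $\lambda/r$. Hence $r^2|V|\lesssim\lambda b^2j^2+r^2$, and the $L^2$-norm of $V$ on the neck is $O(b^2+\sigma)=O(\varepsilon^2)$.

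We have $\zeta(\varrho)=\log(2\varrho)-1+O(\varrho^{-2}(1+\log\varrho))$. Both the neck and the graph of $\varepsilon\varphi$ satisfy $\partial_r(r\cos\theta)=-2Hr$ and $\partial_rx=\cot\theta$. Integrating, we see that on $[\sigma,2\sigma]$ the two functions $x(r)$ differ by $O(\lambda\log(1/\lambda)+\sigma^4|\log\sigma|^k)$. We join them there with a cut-off function, which gives $V=O(|\log\sigma|^k)$ on this annulus, and we reflect in $\{x=0\}$.

The result is a smooth surface $f_0\in\B$ with $\W$ close to $8\pi$ and $\|V\|+|\Ar-8\pi|\lesssim\varepsilon$. It has $h=\varepsilon\varphi$ for $d\ge3\sigma$, and the $L^2$-norm of $V$ on the remaining part is $o(\varepsilon)$. So the right-hand side of \eqref{eq:project} differs from $F(\varepsilon\varphi)-\varepsilon\varphi$ by $o(\varepsilon)$ in $L^2$, uniformly for $\lambda^{1/3}\le\rho\le\sigma$. The same holds on a sufficiently small neighbourhood of $f_0$ in $\B$. Since the inverse of $F-\mathrm{id}$ is Lipschitz, $\|u_0-\varepsilon\varphi\|_D=o(\varepsilon)$.\qed

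\end{document}
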